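\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\bS}{\mathbf S}
\newcommand{\hT}{\widehat\Theta}
\newcommand{\unu}{\underline\nu}
\newcommand{\JS}{\mathrm{JS}}
\newcommand{\ST}{\mathrm{ST}}
\newcommand{\out}{\mathrm{out}}

\title{Otto's Mixing Zone as a Limit of Classical Saffman--Taylor Fingers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every viscosity contrast, we construct real-analytic solutions of the fully unstable Muskat problem that exist for all time, start arbitrarily close to the flat interface in $C^\infty$, and converge to Otto's relaxed solution. Their fingers fill exactly its mixing zone. Otto's profile is therefore a limit of ensemble averages of classical flows generated by vanishing perturbations. The same holds for an infinite-dimensional family of non-entropic profiles, so the limit depends on how the interface is perturbed. The proof combines a multiscale expansion with an energy identity that controls a long finger uniformly in its length.
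\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

When a heavy fluid rests on a lighter one in a porous medium, small disturbances of the interface grow into long fingers \cite{ST58}. The sharp-interface model, the Muskat problem, is ill-posed in this regime, and the mathematical theory of the fingering region replaces it by a relaxed problem. In this paper we recover the relaxed evolution of the flat interface from classical solutions of the original equations.

\subsection{Incompressible porous media equation}
Let $\theta=1$ in the heavy fluid and $\theta=-1$ in the light one. In the normalization of \cite{LM26}, the viscosities are $\mu_\pm=1\pm A$ with $|A|<1$, and
\begin{equation}\label{IPM}\tag{IPM}
\partial_t\theta+u\cdot\nabla\theta=0,\qquad \nabla\cdot u=0,\qquad (1+A\theta)u=-\nabla p-\theta e_2 .
\end{equation}
We denote points by $(x,y)$ and study perturbations of the unstable equilibrium $\theta^\circ=\operatorname{sgn}y$.

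\subsection{Muskat equation}
Suppose that $\theta=1$ in the region $\Omega_+(t)$ above a periodic graph $\Gamma(t)=\{y=f(t,x)\}$, and $\theta=-1$ in the region $\Omega_-(t)$ below it. Let $s$ be the arclength, $n=(n_1,n_2)$ the upward normal and $V$ the normal velocity. Writing $u=\nabla^\perp\psi$, with $u\to0$ as $|y|\to\infty$, the system becomes
\begin{align}
\Delta\psi_\pm&=0&&\text{in }\Omega_\pm,\tag{Ma}\label{Ma}\\
\psi_+-\psi_-&=0&&\text{on }\Gamma,\tag{Mb}\label{Mb}\\
\mu_+\partial_n\psi_+-\mu_-\partial_n\psi_-+2n_1&=0&&\text{on }\Gamma,\tag{Mc}\label{Mc}\\
\partial_s\psi_--V&=0&&\text{on }\Gamma.\tag{Md}\label{Md}
\end{align}
We call this the Muskat equation (M). The first three conditions determine the \emph{stream function of} $\Gamma$, and the last one moves the curve. The pressure gradient has the jump
\begin{equation}\label{gamma}
\nabla p_--\nabla p_+=\gamma n,\qquad \gamma=2(A\,\partial_s\psi+n_2).
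\end{equation}
Thus $-\gamma$ is the Saffman--Taylor (or Rayleigh--Taylor) function. The interface is \emph{fully unstable} if $\gamma>0$ everywhere.

\subsection{Background}
The problem is locally well-posed when $\gamma<0$ \cite{CCG11,Ma20}, and ill-posed in Sobolev spaces in the unstable regime \cite{SCH04}. By relaxing a time discretization, Otto \cite{Ot99} found that the coarse-grained phase starting from $\theta^\circ$ should be the entropy solution of
\begin{equation}\label{law}
\partial_t\Theta-\partial_yF(\Theta)=0,\qquad F(\vt)=\frac{1-\vt^2}{1-A\vt}.
\end{equation}
With $\lambda=-F'$, this is the rarefaction wave $y=t\lambda(\Theta)$, which occupies the mixing zone
\begin{equation}\label{zone}
-\frac{2t}{1+A}<y<\frac{2t}{1-A}.
\end{equation}

Convex integration leads to the same profile. Following \cite{CFG11}, the relaxation of \eqref{IPM} was computed in \cite{Sz12} for $A=0$ and in \cite{Me22,LM26} for $A\ne0$. Its solutions are called subsolutions, and $(\Theta,0,-F(\Theta)e_2)$ is an extremal one, the three entries standing for the averages of $\theta$, $u$ and $\theta u$. Curved interfaces are treated in \cite{CCF21,FS18,CFM22,CFG25,LM26}. The solutions of \eqref{IPM} obtained in this way are weak solutions, with both fluids present at all scales in the mixing zone.

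These results do not say whether the mixing zone is related to the fingers of classical flows. Motivated by simulations and by spontaneous stochasticity in shear layers \cite{TBM20}, Luna-Velasco and Mengual \cite[Section~1.4]{LM26} ask whether some subsolution is the ensemble average of flows generated by vanishing perturbations, with the fingers lying inside its mixing zone.

Few time-dependent solutions of the two-phase problem are known explicitly \cite{Ho00,Cr06}. The closest earlier result is the solution of Jacquard and S\'eguier \cite{JS62}, recalled in Section~\ref{sec:JS}. Its rescalings converge to the two-shock solution of \eqref{law} with $\Theta=0$ in $\{|y|<t\}$. For $A=0$ this zone is half as wide as \eqref{zone}. To our knowledge, no classical solutions were known to approach Otto's profile.

\subsection{Main results}

\begin{theorem}\label{thm:otto}
Let $|A|<1$. There exist $\eps_j\to0$ and real-analytic solutions $f_j:\R\times\R\to\R$ of the Muskat equation, even and $2\pi\eps_j$-periodic in $x$ and fully unstable at all times, such that
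\[
\|f_j(0,\cdot)\|_{C^k(\R)}\longrightarrow0\qquad\text{for every }k,
\]
and
\[
\sup_{t\ge0,\ |x|\le\pi}\ \frac{\bigl|f_j(t,\eps_jx)-t\,\lambda\bigl(1-\tfrac{2|x|}\pi\bigr)\bigr|}{1+t}\longrightarrow0 .
\]
\end{theorem}

For $A=0$ we have $\lambda(\vt)=2\vt$, so the interfaces look like saw-teeth of vanishing period oscillating between $y=\pm2t$.

Theorem~\ref{thm:otto} is a special case of the next result. A \emph{profile} is a convex function $\Lambda\in C^\infty([-1,1])$ with $\Lambda(0)=\Lambda'(0)=0$. For $t\ge0$, set
\begin{equation}\label{edges}
Y_\pm(t)=\pm\sup_{|\vt|<1}\frac{tF(\vt)-\Lambda(\vt)}{1\mp\vt},
\end{equation}
and let $\Phi_\Lambda(t,\vt)$ be the truncation of $\Lambda'(\vt)+t\lambda(\vt)$ to the interval $[Y_-(t),Y_+(t)]$. Its inverse
\[
\Theta_\Lambda(t,y)=\frac12\int_{-1}^1\operatorname{sgn}\bigl(y-\Phi_\Lambda(t,\vt)\bigr)\,d\vt
\]
is a weak solution of \eqref{law} with initial datum $\theta^\circ$ and mixing zone $\{Y_-<y<Y_+\}$. Different profiles give different solutions, and $\Lambda=0$ gives Otto's (see Section~\ref{sec:profiles}).

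\begin{theorem}\label{thm:main}
Let $|A|<1$ and let $\Lambda$ be a profile. Then Theorem~\ref{thm:otto} holds with $t\lambda(\cdot)$ replaced by $\Phi_\Lambda(t,\cdot)$.
\end{theorem}

\begin{corollary}\label{cor}
Translate $f_j$ horizontally by a random amount, uniformly distributed over one period, and let $(\theta_j,u_j)$ be the resulting random solution of \eqref{IPM}. Then
\[
\E\,(\theta_j,u_j,\theta_ju_j)\longrightarrow\bigl(\Theta_\Lambda,\,0,\,-F(\Theta_\Lambda)e_2\bigr)
\]
weakly in $L^2_{\rm loc}([0,\infty)\times\R^2)$, and $\E\,\theta_j\to\Theta_\Lambda$ almost everywhere. Every realization has the same weak limit. Moreover, $\min_xf_j\to Y_-$ and $\max_xf_j\to Y_+$ locally uniformly in time.
\end{corollary}

For the flat interface, this answers the question of \cite{LM26}. Otto's subsolution is an ensemble average of the proposed kind, globally in time, and its mixing zone is the limit of the fingering regions. However, smallness of the perturbation, even in $C^\infty$, does not select it. If $\Lambda$ is itself drawn at random from a finite set, the initial data still converge surely to $\theta^\circ$, while the macroscopic limit remains random.

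The perturbations are specially constructed, and we make no claim about a prescribed noise, such as a Gaussian one. Curved interfaces also remain open. There one expects the mean flow to tilt the fingers, which would destroy the sign of $\gamma$ used in our proof.

\subsection{Organization of the paper}
\begin{description}
\item[Section~\ref{sec:profiles}] Studies the macroscopic profiles and recalls the local theory.
\item[Section~\ref{sec:sketch}] Presents three exact solutions and outlines the construction.
\item[Section~\ref{sec:invert}] Solves the linearized problem around a Saffman--Taylor finger.
\item[Section~\ref{sec:approx}] Builds an approximate solution of arbitrary order.
\item[Section~\ref{sec:contour}] Derives the energy estimates for its perturbations.
\item[Section~\ref{sec:proof}] Proves the main results.
\item[Section~\ref{sec:elliptic}] Proves the elliptic estimates, uniformly in the length of the interface.
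\end{description}

\subsection{Notation}
\begin{itemize}
\item We work on $\T\times\R$, $\T=\R/2\pi\mathbb Z$, and rescale at the end. We write $v^\perp=(-v_2,v_1)$. The unit tangent $\tau$ and the curvature $\kappa$ satisfy $n=\tau^\perp$ and $\partial_s\tau=\kappa n$.
\item All curves are symmetric under $x\mapsto-x$, and \emph{even} and \emph{odd} refer to this reflection. Stream functions are odd.
\item The tangential velocities are $v_\pm=u_\pm\cdot\tau=-\partial_n\psi_\pm$.
\item Sobolev norms and Fourier multipliers on $\Gamma$, such as $|D|$, are taken in arclength.
\end{itemize}

\section{Macroscopic profiles and local theory}\label{sec:profiles}

Define
\[
U(\vt)=\frac{1+\vt}{1-A\vt},\qquad W(\vt)=\frac{1-\vt}{1-A\vt}.
\]
Then $U'>0$ and $\lambda'>0$ on $[-1,1]$, and direct computation gives
\begin{equation}\label{identities}
\begin{gathered}
F=(1-\vt)U=(1+\vt)W,\qquad \mu_-U+\mu_+W=2,\qquad U-\lambda=(1-\vt)U',\\
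2(1+AU)=\mu_+(U+W)>0,\qquad 1+A\lambda=\frac{1-A^2}{(1-A\vt)^2}>0 .
\end{gathered}
\end{equation}
Given a profile, let
\[
w(t,y)=\max_{\vt}\bigl(\vt y+tF(\vt)-\Lambda(\vt)\bigr).
\]
By \eqref{edges}, $w>|y|$ exactly when $Y_-<y<Y_+$. There the maximizer is interior, solves $y=\Lambda'(\vt)+t\lambda(\vt)$, and hence equals $\Theta_\Lambda$. The Lipschitz function $\max\{w,|y|\}$ therefore has derivatives $\Theta_\Lambda$ in $y$ and $F(\Theta_\Lambda)$ in $t$, which proves \eqref{law}. We also have
\[
t\le\pm Y_\pm(t)\le t|\lambda(\pm1)|,\qquad \lim_{t\to\infty}Y_\pm(t)/t=\lambda(\pm1).
\]
In particular, $\Phi_\Lambda(t,\pm1)=Y_\pm(t)$. Each line $y=\Lambda'(\vt)+t\lambda(\vt)$, $|\vt|<1$, eventually lies in the mixing zone, so $\Theta_\Lambda$ determines $\Lambda$.

\subsection{Confined profiles}
To keep the width of the fingers away from zero, we add a barrier to $\Lambda$. A \emph{confined profile} is a function
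\[
\Lambda(\vt)+d\,\vt^2\exp\frac1{r^2-\vt^2},\qquad|\vt|<r,
\]
where $\Lambda$ is a profile, $d>0$ and $0<r<1$. For $\pm\vt\ge r$ we give it the value $+\infty$ and the derivative $\pm\infty$. The definitions of $Y_\pm$, $\Phi$ and $w$ are unchanged.

\begin{lemma}\label{lem:confine}
For every profile $\Lambda$ there are confined profiles $\Lambda_k$ with $|\Phi_{\Lambda_k}-\Phi_\Lambda|\le C(1+t)/k$.
\end{lemma}

\begin{proof}
Take $r=1-1/k$, and $d$ so small that $\|\Lambda_k-\Lambda\|_{C^1(I)}\le k^{-2}$ on $I=\{|\vt|\le1-2/k\}$. Both $U$ and $\Lambda/(1-\vt)$ are nondecreasing on $[0,1)$, and negative values of $\vt$ do not contribute to $Y_+=\sup\bigl(tU-\Lambda/(1-\vt)\bigr)$. Hence restricting this supremum to $I$ changes it by at most $Ct/k$. The same applies to $Y_-$. Since $\Lambda_k\ge\Lambda$, the edges of the two zones differ by at most $C(1+t)/k$, which proves the estimate on $I$. Outside $I$, both functions lie between their value at the nearest endpoint of $I$ and the corresponding edge. We conclude because $\Phi_\Lambda(t,\cdot)$ is $C(1+t)$-Lipschitz and $\Phi_\Lambda(t,\pm1)=Y_\pm$.
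\end{proof}

By a diagonal argument, it suffices to prove Theorem~\ref{thm:main} for confined profiles. \emph{From now on, $\Lambda$ is a fixed confined profile}, and the macroscopic variables are called $(T,Y)$. For $T\ge0$, the map $\vt\mapsto\Lambda'(\vt)+T\lambda(\vt)$ has derivative $\mathcal J=\Lambda''+T\lambda'\ge c(1+T)$. Its inverse $\hT(T,\cdot):\R\to(-r,r)$ is a smooth solution of \eqref{law}.

Fix $L>\max|\lambda|$ and consider the cone $\{|Y|\le L(1+T)\}$. It contains the mixing zone, and characteristics do not leave it as $T$ increases. We write $q\in S^k$, and say that $q$ has \emph{weight} $k$, if in this cone
\[
|\partial_{T,Y}^\alpha q|\le C_\alpha(1+T)^{k-|\alpha|}\log^{C_\alpha}(2+T)\qquad\text{for all }\alpha .
\]

\begin{lemma}\label{lem:symbols}
We have $\hT\in S^0$, $\mathcal J^{\pm1}\in S^{\pm1}$ and $Y_\pm\in S^1$. In the cone,
\begin{equation}\label{slope}
\frac{c}{(1+T)\log^2(2+T)}\le\partial_Y\hT\le\frac C{1+T},
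\end{equation}
and the upper bound holds everywhere. Moreover, $Y_+'=U(\hT(T,Y_+))$ and $Y_+(0)=\hT(0,0)=0$.
\end{lemma}

\begin{proof}
The form of the barrier gives $|\Lambda^{(j+1)}|\le C_j(1+|\Lambda'|)\log^{2j}(2+|\Lambda'|)$. In the cone, $|\Lambda'(\hT)|\le C(1+T)$. Since $\partial_Y\hT=1/\mathcal J$ and $\partial_T\hT=-\lambda/\mathcal J$, we obtain \eqref{slope} and, by induction, the bounds for $\hT$ and $\mathcal J^{\pm1}$. The edge $Y_\pm$ is the unique root of $w=\pm Y$, where $\partial_Yw=\hT$ and $\partial_Tw=F(\hT)$. Implicit differentiation and \eqref{identities} give the remaining claims.
\end{proof}

\subsection{Local theory}
Reversing time in (M) exchanges the two densities and produces a stable Muskat problem. This was used in \cite{SCH04} to prove ill-posedness. The following is the time-reversed form of \cite[Theorem~1.5]{Ma20} and the comments after it. See also \cite{CCG11}.

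\begin{theorem}\label{thm:local}
The set $\mathcal O$ of fully unstable graphs is open in $H^2(\T)$, and (M) defines a continuous local semiflow on $\mathcal O$ backward in time. If $f(t_*)\in\mathcal O\cap H^3$, the solution is continuous with values in $H^3$ for $t\le t_*$ close to $t_*$. It is real-analytic in $(t,x)$ for $t<t_*$, as long as it stays bounded in $H^3$.
\end{theorem}

A bounded subset of $H^3$ on which $\gamma\ge c>0$ is relatively compact in $\mathcal O$. Hence the solution can be continued backward as long as it stays in such a set. Evenness and the mean of $f$ are preserved.

\section{Sketch of the proof}\label{sec:sketch}

We first record the first variation of (M) and the exact solutions from which the construction is assembled.

\subsection{The first variation}
Suppose that \eqref{Ma}--\eqref{Mc} hold. If $\Gamma$ has normal variation $h$ and $\psi_\pm$ has variation $\dot\psi_\pm$, then the left-hand sides of \eqref{Mb} and \eqref{Mc} vary by
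\begin{equation}\label{variation}
\dot\psi_+-\dot\psi_--(v_+-v_-)h,\qquad
\mu_+\partial_n\dot\psi_+-\mu_-\partial_n\dot\psi_--\partial_s(\gamma h).
\end{equation}
For the second formula, note that $\xi=\mu_+\nabla\psi_+-\mu_-\nabla\psi_-+2e_1$ is divergence-free and equals $\gamma\tau$ on $\Gamma$, by \eqref{gamma}. Thus $n\cdot\partial_n\xi=-\partial_s\gamma$, while $n$ varies by $-\partial_sh\,\tau$.

\subsection{Laminar flows}
Let $0<a<\pi$ and $\vt=1-2a/\pi$. Fill $\{|x|<a\}$ with light fluid and the rest of the cylinder with heavy fluid. By \eqref{identities}, the functions
\[
\psi_-=U(\vt)x,\qquad\psi_+=W(\vt)(\pi-x)
\]
define a steady solution with mean phase $\vt$.

\subsection{Saffman--Taylor fingers}\label{sec:ST}
The finger of half-width $a$ \cite{ST58} is the curve
\[
\Sigma_a=\Bigl\{\cos\frac{\pi x}{2a}=e^{k_a\eta},\ |x|<a\Bigr\},\qquad k_a=\frac{\pi}{2(\pi-a)},
\]
where $\eta=y-Ut$. The map
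\[
x+i\eta=\frac\pi a\zeta+\frac i{k_a}\log\frac{1+e^{i\pi\zeta/a}}2
\]
sends $\{|\operatorname{Re}\zeta|<a,\ \operatorname{Im}\zeta>0\}$ conformally onto the exterior of the finger in $\{|x|<\pi\}$, with $x=\zeta$ for real $\zeta$. Put $K=U+W$ and
\[
\psi_-=Ux,\qquad\psi_+=K\operatorname{Re}\zeta-Wx .
\]
On $\Sigma_a$ we have $\psi_+=Ux$ and $\partial_n\psi_+=-Wn_1$. Since $Ka=\pi W$, the function $\psi_+$ is periodic and decays as $\eta\to+\infty$. By \eqref{identities}, this is a travelling wave of (M), with
\begin{equation}\label{finger}
v_+-v_-=Kn_1,\qquad\gamma=\mu_+Kn_2 .
\end{equation}
The formula shows that $\psi_+$ extends harmonically to a neighborhood of $\Sigma_a$ of fixed width. As $\eta\to-\infty$, the finger approaches the laminar flow at the rate $e^{k_a\eta}$, with all spatial derivatives.

Fingers pointing downward are obtained from the symmetry of \eqref{IPM}
\begin{equation}\label{symmetry}
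(x,y,\theta,A)\longmapsto(\pi-x,-y,-\theta,-A).
\end{equation}

\subsection{The Jacquard--S\'eguier solution}\label{sec:JS}
With $b=e^t/2$ and $\zeta=e^{y+ix}$, this solution \cite{JS62,Ho00} is
\[
\sinh f^{\JS}=b\cos x,\qquad\psi_+=\arg(1-b/\zeta),\qquad\psi_-=\arg(1+b\zeta).
\]
Let us verify it. On the interface, both $\psi_\pm$ equal $\arg(\cosh y+ib\sin x)=\arcsin(b\sin x/\sqrt{1+b^2})$. The $x$-derivative of this expression is $\tanh f^{\JS}=\partial_tf^{\JS}$. This gives \eqref{Mb} and \eqref{Md}. The interface is a level set of both $|\zeta-b|$ and $|b+1/\zeta|$, so $\partial_n(\psi_\pm\pm x)=0$, which gives \eqref{Mc} for every $A$. Finally, $\gamma=2(1+A\tanh y)n_2>0$.

As $t\to-\infty$, $f^{\JS}$ tends to zero. For large $t$, write the interface as $\cos x=e^{y-t}-e^{-y-t}$. In $\{y\ge-2\}$ the solution then differs by $O(e^{-t})$ from the finger $\Sigma_{\pi/2}$ with tip at $y=t$, which has the same $\psi_+$.

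\subsection{The construction}
We look for a $2\pi$-periodic solution that leaves the flat interface along $f^{\JS}$. Over times of order $1/\eps$, its two tips then become thinner and faster. Each tip is a slowly modulated Saffman--Taylor finger. Between the tips the flow is almost laminar, with mean phase $\hT(\eps t,\eps y)$. Formal long-wave expansions of such flows are classical \cite{ZY92}. We match them to the tips at every order, as is done for viscous shock layers in \cite{GX92}.

To pass to an exact solution, we solve backward from a time $t_*$ and let $t_*\to\infty$, as in \cite{Mer90}. This is the well-posed direction, but the standard estimates do not suffice. The coefficient $\gamma$ is almost zero along the sides of the fingers, while the strain near the tips has order one. Gronwall's lemma would therefore lose a factor $e^{Ct}$, whereas the error of the expansion is only polynomially small.

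The key point is identity \eqref{key}. In the natural energy norm, it bounds the backward growth rate of perturbations by the Lipschitz constant of
\[
Q=\beta\nabla p_-+(1-\beta)\nabla p_+
\]
for an \emph{arbitrary} function $\beta:\Gamma\to[0,1]$. The pressure gradient is constant inside a Saffman--Taylor finger. We therefore take $\beta=1$ near the upper tip and $\beta=0$ near the lower one. Up to an integrable term, the growth rate becomes $C\eps/(1+\eps t)$, and the loss is only polynomial.

\section{Inverting the linearized finger equation}\label{sec:invert}

A smooth function on $\Sigma_a$, or on one of its sides, is \emph{localized} if each of its derivatives decays exponentially as $|\eta|\to\infty$.

\begin{lemma}\label{lem:invert}
Let $G_\pm,G_1,G_2$ be odd and let $G_3$ be even. Assume that all of them are localized and that $\int_{\Sigma_a}G_3\,ds=0$. Then the problem
\begin{equation}\label{linear}
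\begin{gathered}
\Delta\dot\psi_\pm=G_\pm\quad\text{in }\Omega_\pm,\\
\dot\psi_+-\dot\psi_--Kn_1h=G_1,\qquad\partial_s\dot\psi_-=G_3\quad\text{on }\Sigma_a,\\
\mu_+\partial_n\dot\psi_+-\mu_-\partial_n\dot\psi_--\mu_+K\partial_s(n_2h)=G_2\quad\text{on }\Sigma_a
\end{gathered}
\end{equation}
has a localized solution, with $\dot\psi_\pm$ odd and $h$ even. It depends linearly on the data and smoothly on $a$.
\end{lemma}

\begin{proof}
Odd functions on $\T\times\R$ satisfy Poincar\'e's inequality. The Lax--Milgram lemma with a weight $e^{c|\eta|}$, $c$ small, and local regularity show that Dirichlet problems in $\Omega_\pm$ with odd localized data have odd localized solutions.

The primitive $\int_{-\infty}^sG_3$ is odd and localized. Let $\dot\psi_-$ solve $\Delta\dot\psi_-=G_-$ with this trace. Next, let $\psi^\sharp$ solve $\Delta\psi^\sharp=G_+$ in $\Omega_+$ with trace $\dot\psi_-+G_1$. The function $(G_2+\mu_-\partial_n\dot\psi_-)/\mu_+-\partial_n\psi^\sharp$ is odd and localized, so it has an even localized primitive $G$.

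We seek $\dot\psi_+=\psi^\sharp+\partial_xB$ with $B$ even and harmonic. The Cauchy--Riemann equations give $\partial_n\partial_xB=\partial_s\partial_\eta B$. Hence the two remaining conditions hold if
\begin{equation}\label{B}
\nabla B-Ge_2=Kh\,n\qquad\text{on }\Sigma_a .
\end{equation}
The tangential part of \eqref{B} reads $\partial_sB=G\tau_2$. The right-hand side is odd and localized, so it has an even localized primitive. Let $B$ be the harmonic extension of this primitive with finite Dirichlet energy. Then $\nabla B$ is localized. This follows from Fourier series as $\eta\to+\infty$, and from Poincar\'e's inequality across the channel as $\eta\to-\infty$. The normal part of \eqref{B} defines $h$.

Finally, identify the fingers by diffeomorphisms that are smooth in $a$ and have bounded derivatives. We choose them to equal the identity for $\eta\ge1$, preserve $\eta$ for $\eta\le-1$, and converge exponentially as $\eta\to-\infty$. The three Dirichlet problems then have coefficients that are smooth in $a$, and they can be differentiated in $a$ in the same weighted spaces.
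\end{proof}

When $a=a(T)\in S^0$, we say that a localized function has weight $k$ if its bounds carry the factor $(1+T)^{k-i}\log^C(2+T)$ after $i$ derivatives in $T$. If $a$ stays in a compact subset of $(0,\pi)$, the solution of \eqref{linear} has the same weight as the data.

\section{The approximate solution}\label{sec:approx}

The next definition lists what is needed for the energy estimates. In it, $\psi$ is the stream function of $\Gamma(t)$, and \eqref{Md} is not assumed.

\begin{definition}\label{def:adm}
A smooth family of even graphs $\Gamma(t)$ is \emph{$(C_*,\omega)$-admissible}, where $\omega=\omega(t)>0$, if the following conditions hold.
\begin{itemize}
\item[(A1)] Normal coordinates are injective up to distance $1/C_*$ from $\Gamma$. The functions $\kappa$, $V$, $\nabla\psi_\pm$ and their spatial derivatives up to order $20$ are bounded by $C_*$.
\item[(A2)] We have $\gamma>0$ and $|\kappa|+|\partial_sv_\pm|\le C_*(\gamma+\omega)$.
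\item[(A3)] For some $\beta:\Gamma\to[0,1]$, the field $Q=\beta\nabla p_-+(1-\beta)\nabla p_+$ extends from $\Gamma$ to $\T\times\R$ with Lipschitz constant at most $C_*\omega$.
\end{itemize}
\end{definition}

For $0<\eps<1/2$, put $T=\eps t$, $Y=\eps y$ and
\[
\nu(t)=\frac{\eps}{1+\eps t},\qquad\unu(t)=\frac{\nu(t)}{\log^2(2+\eps t)},\qquad\delta_k(t)=\eps e^{-ct}+\nu(t)^k .
\]
The constant $c>0$ may decrease from line to line in this section. Note that $t\le1/\nu$ and $\log(2+T)\le C\log(1/\nu)$. For $k\ge2$, the ratio $\delta_k/\unu$ is uniformly small on $[t_0,\infty)$ when $t_0$ is large and $\eps$ is small.

\begin{proposition}\label{prop:approx}
There is a constant $C_*$, depending only on $A$ and $\Lambda$, with the following property. For each integer $m\ge12$ there are $t_0,c,C>0$ such that, for all small $\eps$, there is a family of graphs $\Gamma(t)$, $t\ge t_0$, satisfying:
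\begin{itemize}
\item[(a)] It is $(C_*,\omega)$-admissible with $\omega=\nu+e^{-t}$, and $\min\{\gamma,n_2\}\ge\unu/C_*$.
\item[(b)] We have $\partial_s\psi-V=\partial_sR$, where $R$ is odd and $\|R\|_{H^4}\le C\delta_m$.
\item[(c)] For each fixed $t$, the graph $\Gamma(t)$ converges to $f^{\JS}(t)$ in $C^\infty$ as $\eps\to0$.
\item[(d)] As $\eps\to0$, uniformly for $t\ge t_0$ and for points with $|x|\le\pi$ within distance $\nu$ of $\Gamma(t)$,
\[
\bigl|\eps y-\Phi_\Lambda\bigl(\eps t,1-\tfrac{2|x|}\pi\bigr)\bigr|=o(1)\,(1+\eps t).
\]
\end{itemize}
\end{proposition}

It will be essential that $C_*$ does not depend on $m$.

In the proof, a \emph{configuration} $\bS=(\Gamma,\psi_-,\psi_+)$ consists of a moving curve and two odd functions, defined on neighborhoods of $\overline{\Omega_-}$ and $\overline{\Omega_+}$ of fixed width. Its \emph{defect} consists of the left-hand sides of \eqref{Ma}--\eqref{Md}, which are local expressions. Nearby curves are described by their displacement along a fixed transversal field, chosen horizontal away from the tips. Configurations can then be added and interpolated. Away from the tips, the half of $\Gamma$ in $\{0<x<\pi\}$ is written as $x=g(t,y)$. Estimates with $O(\cdot)$ include any fixed number of derivatives in $(t,x,y)$.

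\subsection{The outer expansion}
We look for a formal solution $g=\sum_j\eps^jg_j(T,Y)$ with
\[
\psi_-=\frac{\sin(\eps x\,\partial_Y)}{\eps\partial_Y}\alpha_-,\qquad
\psi_+=\frac{\sin(\eps(\pi-x)\partial_Y)}{\eps\partial_Y}\alpha_+ ,
\]
where $\alpha_\pm(T,Y)$ are formal series in $\eps$. These expressions are harmonic and odd. Conditions \eqref{Mb} and \eqref{Mc} take the form
\[
g\alpha_--(\pi-g)\alpha_+=\eps^2(\cdots),\qquad\mu_-\alpha_-+\mu_+\alpha_+=2+\eps^2(\cdots),
\]
where each explicit power of $\eps$ comes with one derivative in $Y$. They determine $\alpha_\pm$ recursively from $g$. Up to terms of order $\eps^2$, we get $\alpha_-=U(1-2g/\pi)$ and $\alpha_+=W(1-2g/\pi)$.

Condition \eqref{Md} reads $\partial_Tg+\partial_Y(\psi_-|_{x=g})=0$. At leading order this is \eqref{law}, and we take
\[
g_0=\tfrac\pi2(1-\hT).
\]
At order $j\ge1$ it reads
\[
\partial_Tg_j+\partial_Y\bigl(\lambda(\hT)g_j\bigr)=q_j ,
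\]
where $q_1=0$, and $q_j\in S^{-j-1}$ provided that $g_i\in S^{-i}$ for $i<j$. In the coordinates $(T,\vt)$, the equation is $\partial_T(\mathcal Jg_j)=\mathcal Jq_j$. We set
\[
g_1=0,\qquad g_j=-\frac1{\mathcal J}\int_T^\infty\mathcal Jq_j\,dT'\quad(j\ge2).
\]
Since $\partial_\vt=\mathcal J\partial_Y$ preserves weights, Lemma~\ref{lem:symbols} gives $g_j\in S^{-j}$. This closes the induction.

\subsection{The expansion at the upper tip}
Let $a(T)=g_0(T,Y_+(T))$. Then $a\in S^0$ takes values in a compact subset of $(0,\pi)$, $a(0)=\pi/2$, and $Y_+'$ is the speed of the finger $\Sigma_a$. By \eqref{identities}, at $Y=Y_+$,
\begin{equation}\label{aprime}
a'=-\tfrac\pi2(U-\lambda)\,\partial_Y\hT=-a\,\partial_Y[U(\hT)]<0 .
\end{equation}
We use the moving coordinate
\[
\eta=y-P(T)/\eps,\qquad P=Y_++\sum_{j\ge1}\eps^jP_j(T),
\]
with $P_j\in S^{1-j}$ to be determined.

Substitute $Y=P+\eps\eta$ in the outer series and expand around $Y_+$. For any choice of the $P_j$, this gives a formal solution $\sum_j\eps^j\bS_j^\infty$ whose leading term is the laminar flow of half-width $a$. The term $\bS_j^\infty$ is a polynomial of degree at most $j$ in $\eta$, with coefficients of weight $-j$. It involves only $P_1,\dots,P_j$. The function $P_j$ enters it as $P_j$ times the $Y$-derivative of the leading outer term.

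\begin{lemma}\label{lem:tip}
There are $P_j\in S^{1-j}$, with $P_1(0)=0$, and a formal solution $\sum_j\eps^j\bS_j$ of (M) in the moving frame, such that $\bS_0$ is the finger $\Sigma_a$ and
\[
\bS_j=\chi(\eta)\bS^\infty_j+\mathbf L_j\qquad(j\ge1).
\]
Here $\mathbf L_j$ is localized of weight $-j$, and $\chi$ is a cutoff equal to $1$ for $\eta\le-2$ and to $0$ for $\eta\ge-1$. Moreover, $P_1$ is bounded. The coefficients of $\bS_1^\infty$ and the bounds for $\mathbf L_1$ and $P_1'$ are $O((1+T)^{-1})$, with no logarithm.
\end{lemma}

\begin{proof}
The conditions on the interface are understood by Taylor expansion at $\Sigma_a$. Since $\partial_sx=n_2$, condition \eqref{Md} becomes
\begin{equation}\label{kin}
\partial_s(\psi_--P'x)=\eps V^T,
\end{equation}
where $V^T$ is the normal velocity in the variables $(T,x,\eta)$. At leading order, $\psi_--P'x$ vanishes identically.

Suppose that the terms of order less than $j$ are known. By \eqref{variation}, \eqref{finger} and \eqref{kin}, the equations of order $j$ form a problem \eqref{linear} for $\mathbf L_j$, where $h$ is the normal component of its displacement. The data are localized for every choice of $P_j$. Indeed, as $\eta\to-\infty$, replacing the finger and the known terms by their asymptotic polynomials produces exponentially small errors, and these polynomials solve the equations.

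The contribution of $P_j$ to $G_3$ is $P_j'n_2-P_j\,\partial_Y[U(\hT)]\,\partial_s(\chi x)$. By \eqref{aprime}, its integral over $\Sigma_a$ is $2(aP_j)'$. The solvability condition of Lemma~\ref{lem:invert} is therefore
\[
(aP_j)'=r_j,
\]
with a known function $r_j\in S^{-j}$. We integrate from $T=0$ if $j=1$, and from $T=\infty$ if $j\ge2$. Then $P_j\in S^{1-j}$, the data have weight $-j$, and Lemma~\ref{lem:invert} provides $\mathbf L_j$. We extend its stream functions smoothly across $\Sigma_a$, keeping their parity and their bounds.

For $j=1$, the known terms are multiples of $a'$ and $\partial_Y\hT(T,Y_+)$, with coefficients depending only on $a$. These two quantities are comparable by \eqref{aprime}, so $|r_1|\le C|a'|$. Since $a$ is monotone and bounded, $P_1$ is bounded. All first-order terms are then $O(|a'|)$, and \eqref{slope} concludes the proof.
\end{proof}

\subsection{Gluing}
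Truncate all series, including $P$, at the order $M=2m+8$. The outer series gives a configuration $\bS^{\out}$ with defect $O(\nu^{M/2})$, and
\begin{equation}\label{outer}
\bS^{\out}=\bigl(g_0,\ U(\hT)x,\ W(\hT)(\pi-x)\bigr)+O(\nu^{3/2}).
\end{equation}

\emph{Step 1: the tip and the outer region.}
The term of order $j$ in the tip expansion has size $(\nu\langle\eta\rangle)^j$, up to a power of $\log(1/\nu)$. By Taylor's formula, in $\{\eta\ge-2\nu^{-1/2}\}$ the truncation has defect $O(\nu^{M/2})$ in \eqref{Mb}--\eqref{Md}. For \eqref{Ma}, recall that the leading term is harmonic across $\Sigma_a$, while the Laplacians of the other terms vanish on one side of $\Sigma_a$. Hence, at distance $\varrho$ beyond $\Sigma_a$,
\begin{equation}\label{laplace}
\Delta\psi_\pm=O(\nu\varrho^M).
\end{equation}
The curve is displaced by $O(\nu^{1/2})$, so this is also $O(\nu^{M/2})$.

For $-2\nu^{-1/2}\le\eta\le-2$, the tip expansion equals $\bS^{\out}$ plus its localized terms, up to $O(\nu^{M/2})$. We interpolate between the two expansions in $\{-2\le\nu^{1/2}\eta\le-1\}$. This gives a configuration $\bS^\uparrow$ on $\{y\ge-2\}$ with defect $O(\nu^{M/2})$. For $\eta\ge-3$ it differs from the finger by $O(\nu)$. For $\eta\le-2$,
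\begin{equation}\label{composite}
\bS^\uparrow=\bS^{\out}+\mathbf L(a,\eta)+O\bigl(\nu e^{-c|\eta|}+\nu^{M/2}\bigr),
\end{equation}
where $\mathbf L(a,\cdot)$ is the finger minus the laminar flow. The $\psi_-$ component of $\mathbf L$ is zero.

\emph{Step 2: early times.}
The tips interact with strength $e^{-ct}$, which is not small compared with $\unu$ for moderate $t$. We remove this interaction using the exact solution $\bS^{\JS}$ of Section~\ref{sec:JS}. Let $\bS^{\ST}$ be the finger $\Sigma_{\pi/2}$ with tip at $y=t$, and set
\[
\widetilde\bS^\uparrow=\bS^\uparrow+\chi_1(\eps^{1/8}t)\,(\bS^{\JS}-\bS^{\ST}),
\]
where the cutoff $\chi_1$ equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. For $t\le2\eps^{-1/8}$ we have $P/\eps=t+O(\eps t^2)$ and $a=\pi/2+O(\eps t)$. Therefore, in $\{y\ge-2\}$,
\begin{equation}\label{early}
\bS^\uparrow-\bS^{\ST}=O(\eps t^2),\qquad\bS^{\JS}-\bS^{\ST}=O(e^{-t}).
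\end{equation}
The defects in \eqref{Mb}--\eqref{Md} are smooth local functions of the configuration, and they vanish for $\bS^{\ST}$ and $\bS^{\JS}$. When $\chi_1=1$, the defects of $\widetilde\bS^\uparrow$ and $\bS^\uparrow$ thus differ by a mixed second difference, which is $O(\eps t^2e^{-t})$. For \eqref{Ma} we use \eqref{laplace} with $\varrho=O(\nu^{1/2}+e^{-t})$. When $t\ge\eps^{-1/8}$, we have $1/\nu\le2t^8$, so $e^{-ct}=O(\nu^{M/2})$. In all cases, $\widetilde\bS^\uparrow$ has defect $O(\delta_{M/2})$.

\emph{Step 3: the two halves.}
In the strip $\{|y|\le2\}$ we have $|\eta|\ge t-C$, because $Y_+\ge T$. If $t\le\eps^{-1/8}$, the mean value theorem gives $\mathbf L(a,\eta)=\mathbf L(\pi/2,y-t)+O(\eps e^{-ct})$ there. Let $\bS^{\rm lam}$ be the laminar flow with $a=\pi/2$. By \eqref{composite}, in this strip,
\[
\widetilde\bS^\uparrow=O(\delta_{M/2})+
\begin{cases}
\bS^{\out}+\bS^{\JS}-\bS^{\rm lam},&t\le\eps^{-1/8},\\
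\bS^{\out},&t\ge\eps^{-1/8}.
\end{cases}
\]
Using \eqref{symmetry}, we construct $\widetilde\bS^\downarrow$ on $\{y\le2\}$ from the same outer series. It satisfies the same formula, since $\bS^{\JS}$ and $\bS^{\rm lam}$ are invariant under \eqref{symmetry}. Interpolating in $\{|y|\le1\}$, we obtain a closed curve of length at most $Ct$ and a configuration with defect $O(\delta_{M/2})$. The defect is supported in $\{|y|\le Ct\}$.

\emph{Step 4: the stream function and the area.}
Locally, the curve is close to a piece of a finger or to two vertical lines, with half-width in a compact subset of $(0,\pi)$. Thus the geometric bounds in (A1) hold. By Lemma~\ref{lem:elliptic}, the stream function of the curve differs from the one just constructed by $O(\delta_{M/2-1})$. Hence $\partial_s\psi-V=O(\delta_{M/2-1})$ and $\int V\,ds=O(\delta_{M/2-2})$.

We translate the curve vertically by $\frac1{2\pi}\int_t^\infty\!\int V\,ds\,dt'=O(\delta_{M/2-3})$ and call the result $\Gamma(t)$. Now $\int V\,ds=0$, so $\partial_s\psi-V$ has an odd primitive $R=O(\delta_{M/2-3})$. Its $H^4$ norm is at most $C\delta_{M/2-4}=C\delta_m$. This proves (b), and (c) follows from \eqref{early}.

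\subsection{Completion of the proof of Proposition~\ref{prop:approx}}
The terms of order $j\ge2$ in $\bS^{\out}$ and in the localized parts are $O(\nu^{3/2})$. The changes made in Steps 3 and 4 are $O(\delta_m)$. The constants in these bounds depend on $m$, but for $t_0$ large and $\eps$ small these terms lie below any prescribed multiple of $\unu$. The bounds for all other terms do not depend on $m$. Hence neither do the constants below. By symmetry, it suffices to examine $\widetilde\bS^\uparrow$ in $\{y\ge-1\}$. Condition (A1) holds by construction.

\emph{Positivity.}
For $\eta\ge-3$ the configuration is close to the finger, so $n_2,\gamma\ge c$ by \eqref{finger}. For $\eta\le-2$, the functions $n_2$ and $AV+n_2$ are $-\partial_yg$ and $A\partial_tg-\partial_yg$ divided by $\sqrt{1+(\partial_yg)^2}$. Let $\ell=\frac{2a}\pi\arccos e^{k_a\eta}$ describe the side of the finger. For $\bS^\uparrow$, formulas \eqref{outer} and \eqref{composite} give
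\begin{align*}
-\partial_yg&=-\partial_\eta\ell+\tfrac\pi2\eps\,\partial_Y\hT+O(\nu e^{-c|\eta|}+\nu^{3/2}),\\
A\partial_tg-\partial_yg&=-(1+AU)\partial_\eta\ell+\tfrac\pi2(1+A\lambda)\,\eps\,\partial_Y\hT+O(\nu e^{-c|\eta|}+\nu^{3/2}).
\end{align*}
By \eqref{identities} and \eqref{slope}, in each line the first term is comparable to $e^{k_a\eta}$ and the second is at least $c\unu$. If $e^{k_a\eta}\ge\nu^{1/2}$, the first term absorbs the error. Otherwise the error is $O(\nu^{1+c})$, and the second term absorbs it.

Now consider the correction of Step 2. For $t\le2\eps^{-1/8}$, the first term in each line is $1+o(1)$ times its value for $\bS^{\ST}$. Up to a negligible term containing $\chi_1'$, the correction replaces this value by a convex combination of the values for $\bS^{\ST}$ and $\bS^{\JS}$. By Section~\ref{sec:JS}, both are positive and comparable to $e^{y-t}$ in $\{y\ge-2\}$. We conclude that
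\[
\min\{n_2,\gamma\}\ge c\,(e^{k_a\eta}+\unu).
\]
In particular, $\Gamma(t)$ is a graph.

\emph{Condition (A2).}
It is clear for $\eta\ge-3$. For $\eta\le-2$, \eqref{outer} and \eqref{composite} give
\[
|\kappa|+|\partial_sv_\pm|\le C\bigl(|\partial_y^2g|+|\nabla^2\psi_\pm|\bigr)\le C(e^{k_a\eta}+\omega)\le C(\gamma+\omega).
\]

\emph{Condition (A3).}
Since $\mathbf L$ has no $\psi_-$ component, $\psi_-=U(\hT)x+O(\omega)$ in $\{y\ge-1\}$, including near the tip. Likewise, $\psi_+=W(\hT)(\pi-x)+O(\omega)$ in $\{y\le1\}$. Take $\beta=\beta(y)$ smooth, equal to $1$ for $y\ge1$ and to $0$ for $y\le-1$. Darcy's law and the identity $1-\mu_-U=\mu_+W-1$ give
\[
Q=\bigl(1-\mu_-U(\hT(\eps t,\eps y))\bigr)e_2+O(\omega)\qquad\text{on }\Gamma .
\]
The first term is $C\nu$-Lipschitz on $\T\times\R$ by \eqref{slope}. The remainder is extended using normal coordinates and a cutoff. This proves (a).

\emph{The macroscopic limit.}
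For $t\le\eps^{-1/2}$, both terms in (d) are $O(\eps^{1/2})$. For larger $t$, take a point within distance $\nu$ of $\Gamma(t)$ with $x,y\ge0$. If $\eta\le-\nu^{-1/2}$, then $0\le Y\le Y_+$ and $1-2x/\pi=\hT(T,Y)+O(\nu)$. Otherwise,
\[
|Y-Y_+|\le C\nu^{1/2}(1+T),\qquad 1-2x/\pi\ge\hT(T,Y_+)-C\nu^{1/2}.
\]
By \eqref{slope}, $\Phi_\Lambda(T,\cdot)$ has Lipschitz constant at most $C(1+T)\log^2(2+T)$. This gives (d) in both cases. The case $y\le0$ is symmetric. \qed

\section{Contour dynamics}\label{sec:contour}

In this section $\Gamma(t)$ is any $(C_*,\omega)$-admissible family with $\partial_s\psi-V=\partial_sR$ and $R$ odd. Constants depend only on $A$ and $C_*$, and not on the length of $\Gamma$.

\subsection{The equation for the perturbation}
Let $z$ parametrize $\Gamma$, and let $D_t$ be the time derivative along the normal motion $D_tz=Vn$. Recall that
\[
D_t(ds)=-\kappa V\,ds,\qquad[D_t,\partial_s]=\kappa V\partial_s,\qquad D_tn=-\partial_sV\,\tau,\qquad D_t\kappa=\partial_s^2V+\kappa^2V .
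\]
Consider a smooth even solution of (M) of the form $\tilde z=z+\rho n$. As unknown we use the area density $h=\rho-\kappa\rho^2/2$. The formulas above give
\[
D_t\tilde z\cdot\partial_s\tilde z^\perp=(1-\kappa\rho)(V+D_t\rho)+\rho\,\partial_s\rho\,\partial_sV
=V+D_th-\kappa Vh+\tfrac12\partial_s(\rho^2\partial_sV).
\]
By \eqref{Md}, this equals $\partial_s\Psi[h]$, where $\Psi[h]$ is the stream function of $\tilde z$ evaluated on $\tilde z$. Let $\mathcal M$ be the derivative of $\Psi$ at $h=0$. Then
\begin{equation}\label{heq}
D_th-\kappa Vh=\partial_s\bigl(\mathcal Mh+\mathcal N(h)+R\bigr),
\end{equation}
where $\mathcal N(h)=\Psi[h]-\psi-\mathcal Mh-\frac12\rho^2\partial_sV$. For small $\|h\|_{H^3}$, Lemma~\ref{lem:tame} gives
\begin{equation}\label{Nbound}
\|\mathcal N(h)\|_{H^{7/2}}\le C\|h\|_{H^3}\|h\|_{H^{7/2}},\qquad\|\mathcal N(h)\|_{H^{1/2}}\le C\|h\|_{H^3}^2 .
\end{equation}

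For an odd function $\varphi$ on $\Gamma$, let $\varphi_\pm$ be its decaying harmonic extensions, and set
\[
N_\pm\varphi=\mp\partial_n\varphi_\pm,\qquad N=\mu_+N_++\mu_-N_- .
\]
We have $\mathcal Mh=\dot\psi_\pm-v_\pm h$, where $\dot\psi_\pm$ are harmonic and both expressions in \eqref{variation} vanish. Hence
\begin{equation}\label{NM}
N\mathcal Mh=-\partial_s(\gamma h)-\sum_\pm\mu_\pm N_\pm(v_\pm h).
\end{equation}
Testing with $\mathcal Mh$ and using \eqref{coercive} gives $\|\mathcal Mh\|_{H^{1/2}}\le C\|h\|_{H^{1/2}}$. By Lemma~\ref{lem:DN}, we may then replace $N_\pm$ by $|D|$ in \eqref{NM}, up to a smoothing error. With $\bar v=(\mu_+v_++\mu_-v_-)/2$, we obtain
\begin{equation}\label{principal}
\partial_s\mathcal Mh=\tfrac12|D|(\gamma h)-\partial_s(\bar vh)+\mathcal Sh,\qquad\|\mathcal Sh\|_{H^3}\le C\|h\|_{H^{1/2}} .
\end{equation}

Assume that $\int h\,ds=0$, a condition preserved by \eqref{heq}. Let $\varphi$ be the odd primitive of $h$, so that
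\begin{equation}\label{phieq}
D_t\varphi=\mathcal Mh+\mathcal N(h)+R .
\end{equation}
We use the energies
\[
X_0^2=\int\varphi N\varphi\,ds=\sum_\pm\mu_\pm\int_{\Omega_\pm}|\nabla\varphi_\pm|^2,\qquad X^2=X_0^2+\|\partial_s^3h\|_{L^2}^2 .
\]
The first is the metric for which (M) is a gradient flow; compare \cite{Ot99}. By \eqref{coercive}, $X_0$ is comparable to $\|\varphi\|_{H^{1/2}}$ and $X$ to $\|\varphi\|_{H^4}$.

\begin{proposition}\label{prop:energy}
Let $\gamma_*(t)=\min_{\Gamma(t)}\min\{\gamma,n_2\}$. There are $c_0,C_0>0$, depending only on $A$ and $C_*$, such that the following holds while $X\le c_0\gamma_*$. The perturbed curve satisfies $\min\{\gamma,n_2\}\ge\gamma_*/2$, and for almost every $t$,
\begin{align}
-X_0'&\le C_0\bigl(\omega X_0+X^2+\|R\|_{H^4}\bigr),\label{low}\\
-X'&\le C_0\bigl(\omega X+X_0^{2/7}X^{5/7}+X^2+\|R\|_{H^4}\bigr).\label{high}
\end{align}
\end{proposition}

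The first claim follows from Lemma~\ref{lem:tame}. We prove the two inequalities in turn.

\subsection{The energy identity}
For a vector field $\xi$ on $\Gamma$, define
\[
\mathcal R_\pm(\xi)=\int\Bigl((\xi\cdot\tau)\,h\,N_\pm\varphi\pm\tfrac12(\xi\cdot n)\bigl(h^2-(N_\pm\varphi)^2\bigr)\Bigr)ds .
\]
If $\xi$ is Lipschitz on $\T\times\R$, Rellich's identity states that
\begin{equation}\label{rellich}
\mathcal R_\pm(\xi)=\int_{\Omega_\pm}\nabla\xi:\Bigl(\nabla\varphi_\pm\otimes\nabla\varphi_\pm-\tfrac12|\nabla\varphi_\pm|^2I\Bigr).
\end{equation}
In particular, $|\mathcal R_\pm(\xi)|\le C\|\nabla\xi\|_\infty X_0^2$ and $\mathcal R_\pm(e_2)=0$.

On $\Gamma$ we have $\partial_t\varphi_\pm=D_t\varphi\pm VN_\pm\varphi$. Differentiating the Dirichlet integrals on the moving domains, we get
\[
\frac12\frac d{dt}\int_{\Omega_\pm}|\nabla\varphi_\pm|^2
=\int\Bigl(\partial_t\varphi_\pm\,N_\pm\varphi\mp\tfrac12V|\nabla\varphi_\pm|^2\Bigr)ds
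=\int D_t\varphi\,N_\pm\varphi\,ds-\mathcal R_\pm(Vn).
\]
By \eqref{NM} and the symmetry of $N_\pm$,
\[
\int\mathcal Mh\,N\varphi\,ds=\int\gamma h^2\,ds-\sum_\pm\mu_\pm\mathcal R_\pm(v_\pm\tau).
\]
Now $v_\pm\tau+Vn=u_\pm-(\partial_sR)n$, while Darcy's law and \eqref{gamma} give
\[
\mu_+u_+=-Q-e_2+\beta\gamma n,\qquad\mu_-u_-=-Q+e_2-(1-\beta)\gamma n .
\]
The terms containing $\gamma n$ are evaluated from the definition of $\mathcal R_\pm$. Together with \eqref{phieq}, this yields
\begin{equation}\label{key}
\begin{aligned}
\frac12\frac d{dt}X_0^2={}&\frac12\int\gamma\Bigl(h^2+\beta(N_+\varphi)^2+(1-\beta)(N_-\varphi)^2\Bigr)ds\\
&+\sum_\pm\mathcal R_\pm\bigl(Q+\mu_\pm(\partial_sR)n\bigr)+\int\bigl(\mathcal N(h)+R\bigr)N\varphi\,ds .
\end{aligned}
\end{equation}
The first term is nonnegative. By (A3) and \eqref{rellich}, the second is bounded by $C(\omega+\|R\|_{H^4})X_0^2$. By \eqref{Nbound}, the third is bounded by $C(X^2+\|R\|_{H^4})X_0$. Since $X_0\le1$, this proves \eqref{low}.

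\subsection{The higher-order estimate}
Let $q=\partial_s^3h$, and write $|D|=\mathcal H\partial_s$, where $\mathcal H$ is the Hilbert transform. From \eqref{heq} and \eqref{principal},
\[
D_tq=\tfrac12|D|(\gamma q)+\tfrac32\mathcal H(q\,\partial_s\gamma)-\bar v\,\partial_sq+4(\kappa V-\partial_s\bar v)q+\partial_s^4(\mathcal N(h)+R)+E,
\]
with $\|E\|_{L^2}\le C\|h\|_{H^2}$.

We use the standard commutator estimates for Fourier multipliers with smooth symbols. Their constants do not depend on the length of $\Gamma$, because the kernels are periodizations of fixed kernels that decay rapidly at infinity. A multiplier with a bounded, compactly supported symbol is smoothing, also uniformly.

Since $\mathcal H$ is antisymmetric,
\[
|\langle q,\mathcal H(q\,\partial_s\gamma)\rangle|=\tfrac12|\langle q,[\mathcal H,\partial_s\gamma]q\rangle|\le C\|h\|_{H^2}X .
\]
After integration by parts, the terms containing $\bar v$ and $\kappa V$ contribute $\frac72\int(\kappa V-\partial_s\bar v)q^2\,ds$ to $\frac12\frac d{dt}\|q\|_{L^2}^2$. By (A2), this is at least $-C_1\int(\gamma+\omega)q^2\,ds$ for some constant $C_1$.

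Choose a smooth even symbol $J(\xi)$, comparable to $\langle\xi\rangle^{1/2}$, with $J(\xi)^2=\frac12|\xi|-C_1$ for large $|\xi|$. We have
\[
\langle q,J^2(\gamma q)\rangle=\int\gamma|Jq|^2\,ds+\tfrac12\langle q,[J,[J,\gamma]]q\rangle ,
\]
and the double commutator has order $-1$. Therefore
\[
\bigl\langle q,(\tfrac12|D|-C_1)(\gamma q)\bigr\rangle\ge c\gamma_*\|q\|_{H^{1/2}}^2-C\|h\|_{H^2}X .
\]
By \eqref{Nbound}, $|\langle q,\partial_s^4\mathcal N(h)\rangle|\le CX\|q\|_{H^{1/2}}^2+CX^3$. If $c_0$ is small, the first of these two terms is absorbed. We arrive at
\[
-\frac12\frac d{dt}\|q\|_{L^2}^2\le C\bigl(\omega X+\|h\|_{H^2}+X^2+\|R\|_{H^4}\bigr)X .
\]
Interpolation gives $\|h\|_{H^2}\le C\|\varphi\|_{H^3}\le CX_0^{2/7}X^{5/7}$. Adding \eqref{low} multiplied by $X_0$ proves \eqref{high}. \qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Let $C_*$ be given by Proposition~\ref{prop:approx}, and $c_0,C_0$ by Proposition~\ref{prop:energy}. Fix an integer $m\ge4C_0+12$, and let $\Gamma(t)$ be the corresponding approximate solution. The constant $c$ in $\delta_k$ is now fixed. All constants below are independent of $\eps$ and $t_*$.

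\subsection{Solving from infinity}
Given a large time $t_*$, solve (M) backward from $\Gamma(t_*)$, so that $h(t_*)=0$. Suppose that on some interval ending at $t_*$,
\begin{equation}\label{bootstrap}
X\le c_0\unu/C_*,\qquad X^2\le\delta_m .
\end{equation}
Since $\nu'=-\nu^2$, for $t\le t'$ we have
\[
\exp\Bigl(C_0\int_t^{t'}\omega\Bigr)\le C\Bigl(\frac{\nu(t)}{\nu(t')}\Bigr)^{C_0}\le C(1+t'-t)^{C_0}.
\]
In Gronwall's lemma we use the first bound for powers of $\nu$ and the second for exponentials. Then \eqref{low} gives $X_0\le C\delta_{m-1}$. By \eqref{high}, the function $Z=(X+\delta_{m-1})^{2/7}$ satisfies
\[
-Z'\le C_0\omega Z+C\delta_{m-1}^{2/7},\qquad Z(t_*)=\delta_{m-1}(t_*)^{2/7}.
\]
Since $2(m-1)/7>C_0+1$, Gronwall's lemma gives $Z\le C\bigl((\eps e^{-ct})^{2/7}+\nu^{2(m-1)/7-1}\bigr)$. Hence
\begin{equation}\label{closed}
X\le C\delta_{m-5}.
\end{equation}
Fix $t_1\ge t_0$ large and then take $\eps$ small. For $t\ge t_1$, estimate \eqref{closed} improves both inequalities in \eqref{bootstrap} by a factor of two. By Theorem~\ref{thm:local} and continuity, the solution exists on $[t_1,t_*]$ as a fully unstable graph and satisfies \eqref{closed}.

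Now let $t_*\to\infty$ with $\eps$ fixed. On each compact time interval, the graphs are bounded in $H^3$ and Lipschitz in time with values in $L^2$, and $\gamma$ is bounded below. A subsequence converges in $C_{\rm loc}([t_1,\infty);H^2)$. By Theorem~\ref{thm:local}, the limit $f^\eps$ is a fully unstable real-analytic solution. It satisfies \eqref{closed}, so it lies within distance $\nu$ of $\Gamma(t)$ if $t_1$ is large. Proposition~\ref{prop:approx}(c),(d) give, as $\eps\to0$,
\begin{equation}\label{limits}
\|f^\eps(t_1)-f^{\JS}(t_1)\|_{H^3}\to0,\qquad
\sup_{t\ge t_1,\ |x|\le\pi}\frac{\bigl|\eps f^\eps(t,x)-\Phi_\Lambda(\eps t,1-\frac{2|x|}\pi)\bigr|}{1+\eps t}\to0 .
\end{equation}
Since $f^{\JS}$ has mean zero, we may subtract the mean of $f^\eps$ without affecting \eqref{limits}.

\subsection{Returning to the flat interface}
Take $\Gamma=\{y=0\}$ as reference curve. Then \eqref{heq} reads $\partial_tf=|D|f+\partial_x\mathcal N(f)$. Let $f$ have mean zero, and denote its homogeneous Sobolev norms by $\|f\|_k$. By Lemma~\ref{lem:tame} and interpolation with $L^2$, for each $k\ge3$ there is $c_k>0$ such that
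\begin{equation}\label{flat}
\frac d{dt}\|f\|_k^2\ge\|f\|_{k+1/2}^2\ge\max\bigl\{\|f\|_k^2,\ \|f\|_k^{2+1/k}\bigr\}\qquad\text{whenever }\|f\|_3\le c_k .
\end{equation}
We take $c_3$ so small that $\gamma\ge1$ when $\|f\|_3\le c_3$.

Fix $t_2<t_1$ with $\|f^{\JS}(t_2)\|_3\le c_3/2$. On $[t_2,t_1]$, the solution $f^{\JS}$ is admissible for some constant, with $\omega=1$, $R=0$ and $\gamma_*\ge c$. With this reference curve, \eqref{high} gives $-X'\le CX$, and $X(t_1)\to0$ by \eqref{limits}. Thus, for small $\eps$, the solution $f^\eps$ extends to $t_2$ and $\|f^\eps(t_2)\|_3<c_3$.

By \eqref{flat} with $k=3$, it then extends to all $t\le t_2$, with $\|f^\eps(t)\|_3\le Ce^{t/2}$. Given $k$, inequality \eqref{flat} therefore applies before a time independent of $\eps$. Its superlinear term bounds $\|f^\eps\|_k$ by a constant after one further unit of backward time. Its linear term then gives
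\begin{equation}\label{decay}
\|f^\eps(t)\|_k\le C_ke^{t/2}\qquad\text{for }t\le-C_k .
\end{equation}

\subsection{Completion of the proof}
The Muskat equation is invariant under scaling and time translation. For any sequence $\eps_j\to0$, the functions
\[
f_j(t,x)=\eps_j\,f^{\eps_j}\bigl(t/\eps_j-\eps_j^{-1/2},\ x/\eps_j\bigr)
\]
are global, fully unstable, real-analytic solutions. By \eqref{decay}, $f_j(0,\cdot)\to0$ in every $C^k$. The functions $f^\eps$ are uniformly bounded for $t\le t_1$. Also, $\Phi_\Lambda$ is Lipschitz in time and vanishes at $t=0$. Hence \eqref{limits} gives the convergence stated in Theorem~\ref{thm:main}, for every confined profile. Lemma~\ref{lem:confine} and a diagonal argument extend it to every profile. Theorem~\ref{thm:otto} is the case $\Lambda=0$. \qed

\begin{proof}[Proof of Corollary~\ref{cor}]
Expectations are horizontal averages. Since $\theta_j=\operatorname{sgn}(y-f_j)$, Theorem~\ref{thm:main} gives $\E\,\theta_j\to\Theta_\Lambda$ whenever $y\ne Y_\pm(t)$, as well as the convergence of the extrema of $f_j$.

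By symmetry and incompressibility, $\E\,u_j=0$ and $\E(\theta_ju_j)=m_je_2$, where $m_j$ vanishes outside the range of $f_j$. Averaging the transport equation gives
\[
m_j=-\partial_t\int_{-\infty}^y(1+\E\,\theta_j)\,dy' ,
\]
which tends to $-F(\Theta_\Lambda)$ in distributions by \eqref{law}.

Finally, multiplying Darcy's law by $u_j$ and integrating over a period gives
\[
\int(1+A\theta_j)|u_j|^2=-\int(\theta_j-\theta^\circ)\,u_j\cdot e_2 .
\]
Thus $u_j$ is bounded in $L^2_{\rm loc}$. A bounded sequence whose horizontal periods tend to zero has the same weak limit as its horizontal averages.
\end{proof}

\section{Estimates for the Dirichlet--Neumann operators}\label{sec:elliptic}

Here $\Gamma$ is a symmetric closed curve winding once around $\T\times\R$ and satisfying the geometric bounds in (A1). No constant depends on its length. We write $|\cdot|_j$ for the norm of $H^j(\Omega_+)\times H^j(\Omega_-)$. Estimates of high order depend on bounds for correspondingly many derivatives of $\kappa$.

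\begin{lemma}\label{lem:elliptic}
For odd $\varphi$,
\begin{equation}\label{coercive}
c\|\varphi\|_{H^{1/2}}^2\le\int\varphi N\varphi\,ds\le C\|\varphi\|_{H^{1/2}}^2 .
\end{equation}
For odd data and $j\ge1$, the problem
\[
\Delta\phi_\pm=G_\pm,\qquad\phi_+-\phi_-=G_1,\qquad\mu_+\partial_n\phi_+-\mu_-\partial_n\phi_-=G_2
\]
has a unique odd solution in $H^1(\Omega_+)\times H^1(\Omega_-)$, and
\[
|\phi|_{j+1}\le C\bigl(|G|_{j-1}+\|G_1\|_{H^{j+1/2}}+\|G_2\|_{H^{j-1/2}}\bigr).
\]
The analogous estimate holds for the Dirichlet problem in each of $\Omega_\pm$.
\end{lemma}

\begin{proof}
Normal coordinates give trace and extension operators with uniform bounds. Odd functions on $\T\times\R$ satisfy $\|\phi\|_{L^2}\le\|\partial_x\phi\|_{L^2}$. Applying this to the function that equals $\varphi_\pm$ in $\Omega_\pm$ gives the lower bound in \eqref{coercive}. The upper bound is Dirichlet's principle.

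After lifting $G_1$, the same Poincar\'e inequality and the Lax--Milgram lemma give the solution and its $H^1$ bound. The higher bounds follow by summing the local elliptic estimates over a cover by balls of fixed radius with bounded overlap. For the Dirichlet problem, extend functions with zero trace by zero.
\end{proof}

The next lemma is a uniform version of a classical fact for planar domains \cite{Ed93}.

\begin{lemma}\label{lem:DN}
For odd $\varphi$, we have $\|(N_\pm-|D|)\varphi\|_{H^3}\le C\|\varphi\|_{L^2}$.
\end{lemma}

\begin{proof}
In complex notation, use the coordinates
\[
(s,r)\longmapsto\sum_{j=0}^6\frac{(ir)^j}{j!}\,\partial_s^jz(s)
\]
in a neighborhood of $\Gamma$ of fixed width. They respect the symmetry, satisfy $\partial_r=\partial_n$ at $r=0$, and solve the Cauchy--Riemann equations up to $O(r^6)$. Thus the Laplacian is a multiple of $\partial_s^2+\partial_r^2$, plus a second-order operator whose coefficients vanish to order five at $r=0$.

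Let $\tilde\varphi$ be $e^{-|r||D|}\varphi$ times an even cutoff in $r$. For $|r|\le1$ and $l\le k$, the operators $|r|^k|D|^le^{-|r||D|}$ are uniformly bounded on $L^2$. Hence $|\Delta\tilde\varphi|_3\le C\|\varphi\|_{L^2}$. The functions $\varphi_\pm-\tilde\varphi$ are odd and vanish on $\Gamma$, so Lemma~\ref{lem:elliptic} bounds their $H^5$ norms by $C\|\varphi\|_{L^2}$. Taking normal derivatives on $\Gamma$ concludes the proof.
\end{proof}

\begin{lemma}\label{lem:tame}
Assume either (A1) and $k\in\{2,3\}$, or that $\Gamma$ is flat and $k\ge2$. If $\|h\|_{H^3}\le c_k$, then
\[
\|\Psi[h]-\psi-\mathcal Mh\|_{H^{k+1/2}}\le C_k\|h\|_{H^3}\|h\|_{H^{k+1/2}} .
\]
Moreover, the values of $n$ and $\gamma$ at $\tilde z(s)$ differ from those at $z(s)$ by at most $C\|h\|_{H^3}$.
\end{lemma}

\begin{proof}
Extend $\rho n$ linearly and symmetrically to a vector field $\xi$ with $|\xi|_{j+1}\le C\|\rho\|_{H^{j+1/2}}$ for $j=2,k$. Then $\mathrm{id}+\xi$ is a diffeomorphism. Conditions \eqref{Ma}--\eqref{Mc} state that $\nabla\cdot(\mu\nabla\psi+\theta e_1)=0$, where $\mu=1+A\theta$. If $\tilde\psi$ is the stream function of the perturbed curve, then $e=\tilde\psi\circ(\mathrm{id}+\xi)-\psi$ solves
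\[
\nabla\cdot(\mu\nabla e+G)=0,\qquad G=\mu\,\mathsf a(\nabla\xi)(\nabla\psi+\nabla e)+\theta\,\mathsf b(\nabla\xi),
\]
where $\mathsf a$ and $\mathsf b$ are smooth and vanish at zero. Lemma~\ref{lem:elliptic}, Moser's inequalities and the embedding $H^2\subset L^\infty$ give
\[
|e|_{j+1}\le C|G|_j\le C|\nabla\xi|_j\,(1+|e|_3)+C|\nabla\xi|_2\,|e|_{j+1}.
\]
For small $c_k$ the equation can therefore be solved by iteration, and $|e|_{j+1}\le C|\nabla\xi|_j$, first for $j=2$ and then for $j=k$. The case $j=2$ and \eqref{gamma} prove the last assertion.

The part of $G$ that is linear in $\xi$ produces the first variation $\mathcal M\rho$. In particular, $\mathcal M$ is bounded on $H^{k+1/2}$. The rest of $G$ has norm $|\cdot|_k$ at most $C|\nabla\xi|_2|\nabla\xi|_k$. Applying Lemma~\ref{lem:elliptic} and taking traces proves the estimate with $\mathcal M\rho$ in place of $\mathcal Mh$. The difference $\rho-h=\kappa\rho^2/2$ obeys the same bound.
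\end{proof}

\end{document}
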